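\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\bT}{\mathbf T}
\newcommand{\m}{\mathbf m}
\newcommand{\n}{\mathbf n}
\newcommand{\e}{\mathbf e}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
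\newcommand{\Xc}{\check X^\circ}
\newcommand{\Oc}{\check O}
\newcommand{\br}[1]{[\![#1]\!]}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title{A mirror theorem for singular Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rietsch and Williams proposed a superpotential $W^\lambda$ for each Grassmannian Schubert variety $X_\lambda$. Since $X_\lambda$ is singular, it has no quantum cohomology with which $W^\lambda$ could be compared. We attach to every Schubert variety $X$, in any flag variety $G/P$, a module with connection, its \emph{quantum Chow module}. It is defined by generators and relations from families of rational curves in $X$, with no hypothesis on the singularities. We prove that it is isomorphic to the equivariant Brieskorn lattice of a superpotential on a Langlands dual open Richardson variety. When $X$ has a suitable weak Fano small resolution $Z$, we prove that it is also the equivariant quantum $D$-module of $Z$, so that the Jacobi ring is the quantum cohomology of $Z$. Finally, we show that every $X_\lambda$ has such a resolution and that its superpotential is $W^\lambda$. Thus $W^\lambda$ is a mirror in the sense of Gromov--Witten theory.
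\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mirror symmetry predicts that the quantum cohomology of a Fano manifold is the Jacobi ring of a function $W$, the superpotential. In a stronger form it predicts that the quantum connection is the Gauss--Manin connection on the Brieskorn lattice of $W$. For flag varieties the superpotential was found by Rietsch \cite{Rie}, and the stronger form is known through work of Marsh--Rietsch, Lam--Templier and, in general, Chow \cite{MR,LT,Chow}.

Rietsch and Williams \cite{RW} wrote down a conjectural mirror $(\Xc_\lambda,W^\lambda)$ for each Schubert variety $X_\lambda$ in a Grassmannian, and showed that its tropicalisations cut out the Newton--Okounkov bodies of $X_\lambda$. As they explain, the usual predictions cannot even be stated for $X_\lambda$, because it is almost never smooth. In this paper we give the stronger prediction a meaning for every Schubert variety of every Lie type, and we prove it.

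The smallest singular example shows what to expect. For $\lambda=(2,1)$, the variety $X_\lambda$ is the quadric threefold with one node, and
\[
W^\lambda=p_{(1)}+\frac{p_{(2)}}{p_{(1)}}+\frac{p_{(1,1)}}{p_{(1)}}+\frac{q_1}{p_{(2)}}+\frac{q_2}{p_{(1,1)}}.
\]
If we call the last two summands $D_1$ and $D_2$, then the Jacobi ring has the relations
\[
D_1^2=(q_1/q_2)\,D_2^2,\qquad D_2^2\,(D_1+D_2)=q_2 .
\]
Expanded in $q_1/q_2$, this is the quantum cohomology of one small resolution of $X_\lambda$. Expanded in $q_2/q_1$, it is that of the other. So the object mirror to $W^\lambda$ should depend on $X_\lambda$ only in codimension one.

Now let $X=X_w\subseteq G/P$ be any Schubert variety. Its open cell is a unipotent group $U$, and the complement is a union of Schubert divisors $D_i=X_{ws_{\beta_i}}$. Let $\cG$ be the space of maps $\PP^1\setminus\{0\}\to U$ which send $\infty$ to the identity. The \emph{quantum Chow module} $\cF(X)$ is generated by the torus-invariant subvarieties $C$ of $\cG$, over the polynomial ring in equivariant parameters $t$, a loop parameter $z$, and one parameter $q_i$ for each $D_i$. Its relations deform rational equivalence. Namely, given a rational function $f$ on $C$, we let the curves cross the $D_i$ at further moving points, each crossing weighted by $q_i$. We then count also the zeros and poles which $f$ acquires when these points run into $0$. See Definition~\ref{d:F}.

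On the mirror side, let $\Oc$ be the Schubert cell of $w^{-1}$ in the Langlands dual full flag variety, and let $\Xc$ be its intersection with the opposite big cell. The superpotential is the function
\begin{equation}\label{e:W}
W=\chi+\sum_i q_i\theta_i
\end{equation}
on $\Xc$. Here $\chi$ is the sum of the simple root coordinates on the opposite big cell, and $\theta_i$ is the root coordinate of weight $\beta_i^\vee$ on $\Oc$. We write $\cB(X)$ for the equivariant Brieskorn lattice of $W$, and $\omega$ for the standard volume form on $\Xc$. Both $\cF(X)$ and $\cB(X)$ carry operators $\nabla_i$ covering $z\,\partial/\partial q_i$.

\subsection{Main results}

Our first theorem holds for all Schubert varieties. They need not be $\mathbb Q$-Gorenstein, and no parameter is inverted or completed.

\begin{mainthm}\label{t:1}
For every Schubert variety $X\subseteq G/P$ there is an isomorphism
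\[
\cF(X)\cong\cB(X)
\]
of graded $\C[t,z,q]$-modules which commutes with the $\nabla_i$. It sends the constant curve to $\omega$. More generally, it sends each Mirkovi\'c--Vilonen cycle $C\subset\cG$ to $\theta_C\,\omega$, where $\theta_C$ is the corresponding element of the Mirkovi\'c--Vilonen basis.
\end{mainthm}

Our second theorem identifies both sides with Gromov--Witten theory. By a \emph{weak Fano model} of $X$ we mean a smooth projective $(U\rtimes T)$-equivariant compactification $Z$ of $U$, isomorphic to $X$ in codimension one, such that
\begin{enumerate}
\item[(a)] $-K_Z$ is nef, and the $K_Z$-trivial rational curves lie in a closed subset of codimension at least $2$;
\item[(b)] $T$ has finitely many fixed points on $Z$, and they are separated by equivariant divisor classes.
\end{enumerate}
Condition (b) holds for any $T$-stable subvariety of a product of flag varieties. For instance, a smooth Fano Schubert variety is a weak Fano model of itself. Let $\Lambda'$ be the Novikov ring of $Z$ with the $q_i$ inverted. If $Z$ is Fano then $\Lambda'=\C[q^{\pm1}]$.

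\begin{mainthm}\label{t:2}
Let $Z$ be a weak Fano model of a Schubert variety $X$. There is a graded $\Lambda'[t,z]$-linear isomorphism
\[
\cB(X)\otimes_{\C[q]}\Lambda'\;\cong\;H^*_T(Z)[z]\otimes\Lambda'
\]
which sends $\omega$ to $1$, and $q_i\nabla_i$ to the quantum connection $zq_i\partial_{q_i}+D_i\star$. At $z=0$ it is a ring isomorphism from the equivariant Jacobi ring to the equivariant quantum cohomology of $Z$. In particular,
\[
\Jac(W)\otimes_{\C[q]}\Lambda'\cong QH^*(Z;\Lambda'),\qquad q_i\theta_i\mapsto D_i .
\]
\end{mainthm}

Our third theorem returns to the setting of \cite{RW}. Order the removable boxes $c_1,\dots,c_d$ of $\lambda$ so that the sum of row and column index weakly decreases. Let $R_j$ be the set of boxes which lie weakly northwest of $c_j$ but of no $c_l$ with $l>j$. It is a rectangle, say of size $h_j\times w_j$.

\begin{mainthm}\label{t:3}
For a Grassmannian Schubert variety $X_\lambda$, the pair $(\Xc,W)$ is isomorphic to the pair $(\Xc_\lambda,W^\lambda)$ of Rietsch and Williams. The Zelevinsky resolution $Z_\lambda$ associated to the order $c_1,\dots,c_d$ is a weak Fano model of $X_\lambda$. Hence the following statements hold.
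\begin{enumerate}
\item Over $\Lambda'$, the Brieskorn lattice and the Jacobi ring of $W^\lambda$ are the quantum $D$-module and the quantum cohomology of $Z_\lambda$.
\item For general $q$, the function $W^\lambda$ has $\prod_j\binom{h_j+w_j}{h_j}$ critical points, counted with multiplicity.
\item If $X_\lambda$ is Gorenstein, then \textup{(1)} holds for all its Zelevinsky resolutions, and the number in \textup{(2)} is the dimension of the intersection cohomology of $X_\lambda$.
\end{enumerate}
\end{mainthm}

\subsection{Earlier work}

Li, Rietsch and Yang \cite{LRY} were the first to construct a Lie-theoretic superpotential for general Schubert varieties, and they showed that it extends $W^\lambda$. They conjecture that for smooth Fano Schubert varieties its Jacobi ring is the localised quantum cohomology, and they prove this for a smooth Schubert divisor in the complete flag variety of type $A$; see also \cite{CK}. The case $Z=X$ of Theorem~\ref{t:2} proves the corresponding statement for \eqref{e:W}, in all types and at the level of $D$-modules. We expect \eqref{e:W} to be their superpotential up to conventions. Outside the Grassmannian we have not carried out this comparison, and we do not use it.

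The definition of $\cF(X)$ is an algebraic form of Givental's proposal \cite{Giv95} that the quantum $D$-module is the equivariant semi-infinite homology of the loop space. For toric varieties this proposal was made precise in \cite{Iri06,AK}. Braverman \cite{Bra} expressed the $J$-function of a flag variety through volumes of spaces of based maps. Our link to the dual group is the work of Baumann, Kamnitzer and Knutson \cite{BKK} on the Mirkovi\'c--Vilonen basis, and the use of shift operators to prove a mirror theorem follows Iritani \cite{Iri17}. Our method needs the dense unipotent orbit, so it does not cover the skew shaped positroid varieties which are also considered in \cite{RW}.

The paper is organised as follows. Section~\ref{s:notation} fixes notation and defines the Brieskorn lattice. Section~\ref{s:curves} studies rational curves and their jets, and Section~\ref{s:F} defines $\cF(X)$. In Section~\ref{s:MV} we show that Mirkovi\'c--Vilonen cycles generate $\cF(X)$. The three theorems are proved in Sections~\ref{s:proof1}, \ref{s:proof2} and~\ref{s:Grass}. Appendix~\ref{a:clean} proves a statement about Whittaker $D$-modules.

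\section{Notation for Schubert varieties and their superpotentials}\label{s:notation}

\subsection{Schubert varieties and their models}

Let $G$ be a simple, simply connected complex group with maximal torus $T$, opposite Borel subgroups $B_\pm=TN_\pm$ and simple roots $\alpha_i$. We write $\hgt$ for the height function on the coroot lattice, and $(\ ,\ )$ for the invariant form on $\Lie T$ for which short coroots have square length $2$. Let $\bT=T\times\C^*$ and $S=H^*_{\bT}(\mathrm{pt})=\C[t,z]$, where $t\in\Lie T$. Chow groups have complex coefficients, and degrees are complex degrees.

Let $P\supseteq B_-$ be parabolic, let $w$ be a minimal coset representative, and let $X=\overline{B_-wP/P}$. Fix a reduced expression, and set
\[
v=w^{-1}=s_{i_1}\cdots s_{i_\ell},\qquad \beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}.
\]
The $\beta_k$ are the roots of $U=N_+\cap vN_-v^{-1}$. Translating by $v$, we identify $X$ with the closure of the free $U$-orbit of the base point $o$.

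Let $Y\to X$ be the Bott--Samelson resolution for the word $(i_\ell,\dots,i_1)$; see \cite[\S2.2]{BK}. It is a tower of $\PP^1$-bundles $Y=Y_1\to\dots\to Y_\ell\to Y_{\ell+1}=\mathrm{pt}$. The boundary $Y\setminus U$ has components $D_1,\dots,D_\ell$, where $D_k$ is the preimage of a section of $Y_k\to Y_{k+1}$. Each boundary stratum lies in a chart which is a representation of $T$, in which the $D_k$ containing the stratum are coordinate hyperplanes and the other $D_k$ are absent. If $L_\varpi$ is the pullback from $G/B_-$ of the nef line bundle of a dominant weight $\varpi$, then
\begin{equation}\label{e:BS}
L_\varpi\sim\sum_k\langle\varpi,\beta_k^\vee\rangle D_k,\qquad -K_Y\sim\sum_k(1+\hgt\beta_k^\vee)D_k .
\end{equation}

\begin{definition}
A \emph{model} is a normal projective $(U\rtimes T)$-equivariant compactification $Z$ of $U$ whose boundary divisors are the birational transforms of the $D_k$ for $k$ in some subset $I(Z)\subseteq\{1,\dots,\ell\}$. We denote them again by $D_k$.
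\end{definition}

Both $Y$ and $X$ are models, and $I(X)$ is the set of $k$ for which $ws_{\beta_k}$ is a minimal coset representative of length $\ell-1$. On a smooth model the $D_k$ form a basis of the Picard group. We record a curve class by its intersection numbers $\n\in\Z^{I(Z)}$ with them, and we write $\e_k$ for the standard basis vectors.

\subsection{The superpotential and its Brieskorn lattice}

Let $\check G$ be the simply connected cover of the Langlands dual group, with subgroups $\check T,\check B,\check N,\check N_-$ and simple root subgroups $x_i,y_i$. The coordinate ring of $\Oc=\check Nv\check B/\check B$ is graded by the coroot lattice of $G$. It is a polynomial ring on generators of weights $\beta_1^\vee,\dots,\beta_\ell^\vee$. Let
\[
\Xc=\Oc\cap\check N_-\check B/\check B=\{\Delta\ne0\},\qquad\Delta=\prod_i\Delta_i,
\]
where $\Delta_i(nv\check B)$ is the $i$-th principal generalised minor of $n\dot v$. The function $\Delta$ has weight $\sum_k\beta_k^\vee$. For $y\in\check N_-$, let $\chi(y\check B)$ be the sum of the simple root coordinates of $y$. The cell $\Oc$ is transversal to the $\check N_-$-orbits. Therefore the divisor of $\Delta$ is reduced, and $\chi$ has a simple pole along each of its components.

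We use the torus chart $(a_k)\mapsto y_{i_1}(a_1)\cdots y_{i_\ell}(a_\ell)\check B$ of $\Xc$, with the following standard properties \cite{BZ,Rie}. We have $\chi=\sum a_k$, and $a_k$ has weight $-\alpha_{i_k}^\vee$. The $\Delta_i$ are Laurent monomials in the $a_k$. For $\mu$ in the coroot lattice, $a^{(\mu)}:=\prod_ka_k^{\langle\beta_k,\mu\rangle}$ is a Laurent monomial in the $\Delta_i$. The form $\omega=\bigwedge_kd\log a_k$ is $\Delta^{-1}$ times a volume form on $\Oc$.

In Proposition~\ref{p:ring} we obtain distinguished generators $\theta_1,\dots,\theta_\ell$ of $\C[\Oc]$ from the Mirkovi\'c--Vilonen basis. If $k\in I(X)$, then $\beta_k$ spans an extreme ray of the cone generated by $\beta_1,\dots,\beta_\ell$ by a theorem of Dyer; see \cite[\S4]{DH}. The weight space of weight $\beta_k^\vee$ is then a line. So in this case $\theta_k$ is simply the root coordinate, and the basis only fixes its scale.

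\begin{definition}
For a model $Z$, set $W=\chi+\sum_{k\in I(Z)}q_k\theta_k$ and $F=W-\sum_{k=1}^\ell\beta_k(t)\log a_k$. The form $dF$ is regular on $\Xc$. The \emph{Brieskorn lattice} is
\[
\cB(Z)=\frac{\Omega^\ell(\Xc)\otimes S[q]}{(z\,d+dF\wedge)\bigl(\Omega^{\ell-1}(\Xc)\otimes S[q]\bigr)},\qquad \nabla_k=z\partial_{q_k}+\theta_k .
\]
We grade it by $\deg t=\deg z=1$, $\deg q_k=1+\hgt\beta_k^\vee$, and $\deg(g\omega)=-\hgt\gamma$ for $g$ of weight $\gamma$.
\end{definition}

Setting $z=0$ gives the equivariant Jacobi ring, and setting also $t=0$ gives $\Jac(W)$. For $\mu$ in the coroot lattice, the \emph{shift operator} $g(t)\omega\mapsto a^{(\mu)}g(t-z\mu)\omega$ is a bijection of $\cB(Z)$.

\subsection{A period}

For $p\in\Z$ define $[x]_p$ by $[x]_0=1$ and $[x]_{p+1}=(x-pz)[x]_p$. Define an $S[q]$-linear functional on Laurent polynomials by $\langle a^p\rangle=\prod_k[\beta_k(t)]_{p_k}$. It vanishes on the image of each operator $za_k\partial_{a_k}+a_k-\beta_k(t)$. Therefore
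\[
\Pi(g\omega)=\sum_{\m\in\N^{I(Z)}}\frac{q^\m}{\m!\,z^{|\m|}}\langle g\theta^\m\rangle
\]
is a well-defined map $\cB(Z)\to\C(t,z)[[q]]$. It turns $\nabla_k$ into $z\partial_{q_k}$, and the shift operator into
\begin{equation}\label{e:shift}
\phi(t)\longmapsto\prod_k[\beta_k(t)]_{\langle\beta_k,\mu\rangle}\;\phi(t-z\mu).
\end{equation}

Let $e_i$ be the vector field on the flag variety given by the action of $x_i$, and let $e=\sum_i\frac12(\alpha_i^\vee,\alpha_i^\vee)e_i$.

\begin{lemma}\label{l:Toda}
If $g\in\C[\Oc]$ has weight $\gamma$, then $\bigl((\gamma,t)+\tfrac z2(\gamma,\gamma)\bigr)\langle g\rangle=\langle eg\rangle$.
\end{lemma}

\begin{proof}
We prove this for each monomial $a^p$, where $\gamma=-\sum p_k\alpha_{i_k}^\vee$. Commuting $x_i$ past the factors $y_{i_k}(a_k)$ gives
\[
e(a^p)=-\sum_kc_k\,a_k\,a^p,\qquad c_k=\tfrac12(\alpha_{i_k}^\vee,\alpha_{i_k}^\vee)p_k+\sum_{l>k}(\alpha_{i_k}^\vee,\alpha_{i_l}^\vee)p_l .
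\]
Hence $\langle e(a^p)\rangle=\sum_kc_k(p_kz-\beta_k(t))\langle a^p\rangle$. Clearly $\sum c_kp_k=\frac12(\gamma,\gamma)$. The telescoping identity $\alpha_{i_l}=\beta_l+\sum_{k<l}\langle\alpha_{i_l},\alpha_{i_k}^\vee\rangle\beta_k$ gives $-\sum c_k\beta_k(t)=(\gamma,t)$.
\end{proof}

\section{Geometry of rational curves and their jets}\label{s:curves}

\subsection{Polar parts}

Let $s$ be the coordinate on $\A^1\subset\PP^1$. A \emph{based curve} is a rational map $u:\PP^1\dashrightarrow U$ with $u(\infty)=o$. Let $\cG_p$ be the space of pairs $(x,u)$, where $x\in\A^p$ and $u$ is a based curve with poles in $\{0,x_1,\dots,x_p\}$, and let $\cG=\cG_0$. By bounding the pole orders we see that $\cG_p$ is an increasing union of affine spaces. A \emph{cycle} is an irreducible, closed, finite-dimensional, $\bT$-stable subvariety of $\cG$. Here $T$ acts by conjugation and $\C^*$ rotates $\A^1$. We write $\mathrm{pt}$ for the cycle consisting of the constant curve.

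An \emph{eigenfunction} of weight $\wt(f)=\kappa$ is a nonzero rational function with $f(gy)=\kappa(g)f(y)$ for $g\in\bT$. Thus $\wt(x_j)=z$. The action of $\bT$ on the affine spaces above is linear, and every weight has positive $z$-coefficient. So each $\bT$-stable subvariety $V\subset\cG_p$ has an equivariant multiplicity at the origin \cite[\S4]{Bri}, which we call its \emph{volume} $\vol(V)\in\C(t,z)$. It satisfies $\vol(\mathrm{pt})=1$ and
\begin{equation}\label{e:vol}
\wt(f)\vol(V)=\vol(\dv f).
\end{equation}

Given a based curve $u$ and a finite set $\Sigma\subset\A^1$, there is a unique based curve $u_\Sigma$ with poles in $\Sigma$ such that $u\,u_\Sigma^{-1}$ is regular along $\Sigma$. This is the \emph{polar part} of $u$. For disjoint $\Sigma$ and $\Sigma'$, the map $u\mapsto(u_\Sigma,u_{\Sigma'})$ is a bijection on curves with poles in $\Sigma\cup\Sigma'$, and it is an isomorphism in families. We refer to this as \emph{factorisation}. For $U=\mathbb G_a$ it is the partial fraction expansion, and the general case follows by induction along a central series. In the same way every element of $U(\C((s)))$ has a polar part in $\cG$, which determines its orbit under left multiplication by $U(\C[[s]])$.

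\subsection{Curves in a smooth model}\label{s:quasi}

Let $Z$ be a smooth model, with canonical class $K$. A based curve extends to a morphism $\PP^1\to Z$, of some class $\n(u)\in\N^{I(Z)}$. Let $M_\n$ be the scheme of based curves of class $\n$, and let $A_\n=M_\n\cap\cG$. For a cycle $C$ we write $\n(C)$ for the class of its general member.

Fix a very ample divisor $H=\sum h_iD_i$ with all $h_i>0$. Let $1,\phi_1,\phi_2,\dots\in\C[U]$ be a basis of its sections, consisting of weight vectors with $\phi_j(o)=0$. Let $Q_h$ be the affine space of \emph{based quasimaps} $(P_0,P_1,\dots)$, where $P_0$ is a monic polynomial of degree $h$ and the other $P_j$ have smaller degree. It contains $M_\n$ when $h=H\cdot\n$.

Let $V\subset\cG_p$ be an irreducible closed subvariety whose general member $u$ has class $\n$. For general $u$, the divisor $u^*H$ is cut out by a fixed monomial $P_0$ in $s$ and the $s-x_j$. Setting $P_j=P_0\,\phi_j(u)$ gives a closed embedding $V\subset\A^p\times Q_{H\cdot\n}$. Taking limits of stable maps, we see that
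\begin{equation}\label{e:eff}
\n-\n(u)\text{ is an effective class for every member $u$ of $V$.}
\end{equation}
This class is zero exactly on the open set $V^\circ$ where the quasimap has no base point, and $V^\circ$ is closed in $\A^p\times M_\n$. In particular $A_\n$ is locally closed in $\cG$, and its boundary consists of curves of smaller $H$-degree.

Let $\cJ$ be the space of jets $\operatorname{Spec}\C[s]/s^r\to Z$, on which $U_r=U(\C[s]/s^r)$ acts. We always take $r$ large with respect to the finitely many classes under discussion. Let $\Cont_\n\subset\cJ$ be the locus of jets which have contact order exactly $n_i$ with each $D_i$.

\begin{lemma}\label{l:smooth}
The scheme $M_\n$ is smooth of pure dimension $-K\cdot\n$. The map $U_r\times M_\n\to\cJ$ which sends $(g,u)$ to $g$ times the jet of $u$ at $0$ is smooth. For distinct $x_1,\dots,x_p\in\A^1$, so is the map $U^p\times M_\n\to Z^p$ given by $(g,u)\mapsto(g_ju(x_j))$.
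\end{lemma}

\begin{proof}
The action gives an injection $\Lie U\otimes\mathcal O_{\PP^1}\to u^*T_Z$ whose cokernel $\mathcal T$ is a torsion sheaf. Since $\mathcal O(-1)$ has no cohomology, we get $H^1(u^*T_Z(-\infty))=0$ and $H^0(u^*T_Z(-\infty))=H^0(\mathcal T)$. This proves the first claim. For each of the two maps, the tangent space of the target modulo the group directions is a quotient of $H^0(\mathcal T)$.
\end{proof}

On $\Cont_\n$ the coordinates of $U$ become Laurent series with poles of bounded order. So the polar part is a morphism $\Cont_\n\to A_\n$. Its fibres are the $U_r$-orbits, and taking the jet is a section. For a cycle $C$, let $\widehat C\subset\cJ$ be the closure of the preimage of $C\cap A_{\n(C)}$. It is irreducible, and Lemma~\ref{l:smooth} gives
\begin{equation}\label{e:codim}
\codim\widehat C=-K\cdot\n(C)-\dim C .
\end{equation}
Every irreducible closed $(U_r\rtimes\bT)$-stable subvariety of $\cJ$ is of this form after increasing $r$, because a general arc above it has finite contact orders. The $U_r$-invariant rational functions on $\widehat C$ are the rational functions on $C$.

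The locus $\Cont_{\e_i}$ is open and dense in the divisor of jets centred on $D_i$. Hence $\Theta_i:=\overline{A_{\e_i}}$ is a cycle, and
\begin{equation}\label{e:dimA}
\dim\Theta_i=-K\cdot\e_i-1,\qquad \dim A_\n\le-K\cdot\n-2\quad\text{if }|\n|\ge2 .
\end{equation}
The cycle $\Theta_i$ is the closure of the set of polar parts of arcs which cross $D_i$ transversally at a general point. It therefore depends only on the valuation $D_i$, and it makes sense for singular models too.

\begin{definition}
For a cycle $C$, let $C*\Theta_{j_1}*\dots*\Theta_{j_p}\subset\cG_p$ be the closure of the set of $(x,u)$ such that $0,x_1,\dots,x_p$ are distinct, the polar part $u_0$ lies in $C$, and the polar part at $x_l$ lies in the translate of $\Theta_{j_l}$. We write $C*\Theta_\m$ if each $\Theta_i$ occurs $m_i$ times. A rational function $f$ on $C$ is regarded as the function $f(u_0)$ on $C*\Theta_\m$.
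\end{definition}

\begin{lemma}\label{l:V}
Let $V\subset M_{\n(C)+\m}$ be the scheme of curves whose jet at $0$ lies in $\widehat C$. Then $V$ is reduced and irreducible, and $(C*\Theta_\m)^\circ\to V$ is finite and surjective of degree $\m!$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:smooth} and \eqref{e:codim}, $V$ is reduced of pure dimension $\dim C-K\cdot\m$, and the general member of each component has its jet in $\Cont_{\n(C)}$. By factorisation, the members with this property whose other poles have contact orders $\n_1,\dots,\n_p$ form a family of dimension $\dim C+\sum_j(1+\dim A_{\n_j})$. By \eqref{e:dimA} this is less than $\dim V$ unless all $|\n_j|=1$. So the map is dominant. It is finite because each $x_j$ is a root of the monic polynomial $P_0$. Its degree is the number of ways of labelling the poles.
\end{proof}

\subsection{The Bott--Samelson case}

For $Z=Y$, the charts of Section~\ref{s:notation} show that $\Cont_\n$ has codimension $|\n|$ and is isomorphic to a nonempty open subset of a representation of $\bT$. So $A_\n$ is smooth and irreducible. We write $C_\n$ for its closure; thus $C_{\e_k}=\Theta_k$. By \eqref{e:BS}, a curve in $A_\n$ has degree $\gamma=\sum n_k\beta_k^\vee$ in $G/B_-$, and $\dim C_\n=\hgt\gamma$.

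For any cycle $C$, let $\gamma(C)$ be the degree in $G/B_-$ of its general member. We define the \emph{excess} of $C$ to be
\[
\epsilon(C)=\hgt\gamma(C)-\dim C\ \ge\ 0 .
\]
It is the codimension of $C$ in $C_{\n(C)}$. If $E$ is a $\bT$-stable prime divisor of $C*\Theta_\m$ which lies over $x=0$, then $E$ is a cycle, and \eqref{e:eff} gives
\begin{equation}\label{e:excess}
\epsilon(E)\le\epsilon(C)+1-|\m| .
\end{equation}
Equality holds only if $\gamma(E)=\gamma(C)+\sum m_k\beta_k^\vee$.

\section{The definition of the quantum Chow module}\label{s:F}

For an eigenfunction $g$ on $C*\Theta_\m$, let $\dv^0(g\mid C*\Theta_\m)$ be the part of its divisor which lies over $x=0$. This is a linear combination of cycles. It vanishes for large $|\m|$, by \eqref{e:excess}.

\begin{definition}\label{d:F}
Let $Z$ be a model. The \emph{quantum Chow module} $\cF(Z)$ is the $S[q]$-module generated by symbols $[C]$, one for each cycle, modulo the relations
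\[
R(C,f):=\wt(f)\,[C]-\sum_{\m\in\N^{I(Z)}}\frac{q^\m}{\m!}\dv^0(f\mid C*\Theta_\m),
\]
one for each eigenfunction $f$ on a cycle $C$. It is graded by $\deg[C]=-\dim C$. For $i\in I(Z)$ we set
\[
\nabla_i[C]=\sum_{\m\in\N^{I(Z)}}\frac{q^\m}{\m!}\dv^0(x_1\mid C*\Theta_i*\Theta_\m),
\]
and $\nabla_i(c\,[C])=z(\partial_{q_i}c)[C]+c\,\nabla_i[C]$ for $c\in S[q]$.
\end{definition}

At $q=0$ this is Brion's presentation of the equivariant Chow group of $\cG$ \cite[Theorem~2.1]{Bri}. Note that $\cF(Z)$ depends only on the set $I(Z)$. It is obtained from $\cF(Y)$ by setting $q_k=0$ for $k\notin I(Z)$, and $\cB(Z)$ is obtained from $\cB(Y)$ in the same way.

\begin{example}
Let $X=\PP^1$, so that $\Theta=\{c/s\}$. The function $c$ has weight $\beta+z$ and divisor $[\mathrm{pt}]$. The variety $\Theta*\Theta$ consists of the curves $\frac cs+\frac{c'}{s-x}$ and their limits, and it has coordinates $x$, $c+c'$, $cx$. So $c$ has a simple pole along the divisor $x=0$, which is $C_2$. We get the relation $(\beta+z)[\Theta]=[\mathrm{pt}]-q[C_2]$. On the mirror side $W=\theta^{-1}+q\theta$, and the vector field $\theta^2\partial_\theta$ gives the matching relation $(\beta+z)\theta\omega=\omega-q\theta^2\omega$.
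\end{example}

\begin{proposition}\label{p:welldef}
The operators $\nabla_i$ and the \emph{period map}
\[
\Pi[C]=\sum_\m\frac{q^\m}{\m!}\vol(C*\Theta_\m)
\]
are well defined on $\cF(Z)$, and $\Pi\circ\nabla_i=z\partial_{q_i}\circ\Pi$.
\end{proposition}

\begin{proof}
Let $V=C*\Theta_{j_1}*\dots*\Theta_{j_p}$, and let $g$ be $f$ or $x_1$. Let $E$ be a prime divisor of $V$, or of its normalisation, along which $g$ has a zero or a pole. Let $\Sigma$ be the set of $l$ such that $x_l$ vanishes on $E$. By factorisation, near the generic point of $E$ the variety $V$ is a product $V_\Sigma\times V'$. Here $V_\Sigma$ is built from $C$ and the factors indexed by $\Sigma$, and $V'$ from the other factors. The function $g$ is pulled back from $V_\Sigma$, so $E=E'\times V'$ with $E'$ lying over the origin. Hence
\[
\dv(g)=\sum_\Sigma\dv^0(g\mid V_\Sigma)*\Theta_{\Sigma^c},
\]
where $1\in\Sigma$ if $g=x_1$. Apply \eqref{e:vol} and sum with the weights $q^\m/\m!$. For $g=f$ this gives $\Pi(R(C,f))=0$, and for $g=x_1$ it gives $\Pi\nabla_i=z\partial_{q_i}\Pi$.

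It remains to show that $\nabla_i$ preserves the relations. For a prime divisor $E$ of $C*\Theta_i*\Theta_\m$, let $\tau_E\in\C(E)^*$ be the tame symbol of $(f,x_1)$. It is the product of the norms of $\pm f^{\ord x_1}x_1^{-\ord f}$ over the divisors of the normalisation above $E$. It is an eigenfunction of weight $\ord_E(x_1)\wt(f)-\ord_E(f)z$, and $\sum_E\dv\tau_E=0$ \cite[\S3]{Ros}. We claim that
\[
\nabla_iR(C,f)=\sum_\m\frac{q^\m}{\m!}\sum_{E\text{ over }x=0}R(E,\tau_E).
\]
The weight terms on the right add up to $\wt(f)\nabla_i[C]-z\partial_{q_i}\sum_\m\frac{q^\m}{\m!}\dv^0(f\mid C*\Theta_\m)$. So we need the remaining terms on the right to add up to $-\sum_\m\frac{q^\m}{\m!}\nabla_i\dv^0(f\mid C*\Theta_\m)$. Write each $E$ with $\tau_E\neq1$ as $E'\times V'$. If $1\in\Sigma$ then $\tau_E=\tau_{E'}$, and otherwise $\tau_E=x_1^{-\ord_{E'}f}$. So the identity we need is the part of $\sum_E\dv\tau_E=0$ which lies over $x=0$, summed with the weights $q^\m/\m!$.
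\end{proof}

For a smooth model $Z$ we set $\br C=q^{\n(C)}[C]$. By \eqref{e:codim} it has degree $\codim\widehat C$. In terms of these elements, $\cF(Z)$ deforms the Chow group of the jet space.

\begin{proposition}\label{p:leading}
Let $Z$ be a smooth model and let $\n=\n(C)$. The expressions $q^{\n}R(C,f)$ and $q_i\nabla_i\br C$ are $S$-linear combinations of terms $q^\delta\br E$ with $\delta$ effective. If we keep the terms with $\delta=0$ and replace $\br E$ by $[\widehat E]$, they become
\[
\wt(f)[\widehat C]-\dv(f\mid\widehat C)\qquad\text{and}\qquad n_iz\,[\widehat C]+\dv(\sigma\mid\widehat C),
\]
where $\sigma$ is the coefficient of $s^{n_i}$ in the equation of $D_i$. The second of these represents $D_i\cap[\widehat C]$.
\end{proposition}

\begin{proof}
A component $E$ of a divisor on $C*\Theta_\m$ contributes with $\delta=\n+\m-\n(E)$, which is effective by \eqref{e:eff}. Let $V$ be as in Lemma~\ref{l:V}. The prime divisors $E$ over $x=0$ with $\delta=0$ correspond to the prime divisors $\widehat E\subset\widehat C$ with $\n(E)=\n+\m$. Indeed the pullback of $\widehat E$ to $V$ is $E\cap A_{\n+\m}$. By Lemma~\ref{l:smooth}, the order of $f$ along $\widehat E$ is its order along this divisor of $V$. The only divisor of $(C*\Theta_\m)^\circ$ above it is $E$, which maps to it birationally. So by Lemma~\ref{l:V} the order of $f$ along $E$ in $C*\Theta_\m$ is $\m!$ times its order along $\widehat E$. This proves the first formula.

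The same argument applies to $\sigma$. On $(C*\Theta_\m)^\circ$ it is a unit times the product of the $m_i$ coordinates $x_l$ attached to copies of $\Theta_i$, and these have equal orders along $E$ by symmetry. This proves the second formula. Finally, $\sigma$ is a section of a line bundle with equivariant first Chern class $D_i-n_iz$.
\end{proof}

\section{Mirkovi\'c--Vilonen cycles and the coordinate ring of the dual Schubert cell}\label{s:MV}

In this section and the next, curve classes and the divisor $H$ refer to $Y$.

\begin{lemma}\label{l:generate}
In $\cF(Y)$, each $[C]$ is a sum of terms $c(t,z)\,q^\m[C_\n]$ with $\deg c+|\m|\le\epsilon(C)$.
\end{lemma}

\begin{proof}
We use induction on $(\epsilon(C),H\cdot\n(C))$, ordered lexicographically. Let $\n=\n(C)$. If $\epsilon(C)=0$ then $C=C_\n$. The equivariant Chow ring of $\Cont_\n$ is a quotient of $S$, and $A_\n$ is a smooth retract of $\Cont_\n$. So $A^{\bT}_*(A_\n)$ is generated by the fundamental class. By Brion's presentation there is a homogeneous identity on $A_\n$ of the form
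\[
[C]=c\,[C_\n]+\sum_jc_j\bigl(\wt(f_j)[V_j]-\dv f_j\bigr),\qquad \deg c_j+\epsilon(V_j)+1=\epsilon(C)=\deg c .
\]
Compare this with the relations $R(V_j,f_j)$. We find that in $\cF(Y)$ the difference $[C]-c[C_\n]$ is a combination of terms $c_jq^\m[E]$, where either $\m\ne0$ or $E$ lies in the boundary of $A_\n$. By \eqref{e:excess} we have $\deg c_j+|\m|+\epsilon(E)\le\epsilon(C)$, so the induction hypothesis applies to $E$.
\end{proof}

Let $S_\pm^\mu$ be the orbit of $s^\mu$ under $N_\pm(\C((s)))$ in the affine Grassmannian of $G$. The map $u\mapsto u^{-1}$ identifies $\cG$ with a closed subspace of $S_+^0$, and the curves of degree $\gamma$ are those which land in $S_-^{-\gamma}$. The intersection $S_+^0\cap S_-^{-\gamma}$ has pure dimension $\hgt\gamma$ \cite{MV}. We call the closures in $S^0_+$ of its components the \emph{MV cycles} of weight $\gamma$. Thus the MV cycles contained in $\cG$ are exactly the $C_\n$. (Compare Kamnitzer's description of MV cycles by Lusztig data \cite{Kam}.)

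Embed the affine Grassmannian by the basic representation, and let $\mathsf p_\gamma$ be the ratio of the homogeneous coordinates of the fixed points $s^{-\gamma}$ and $s^0$. It is regular on $S_+^0$ and invertible on $S_+^0\cap S_-^{-\gamma}$, and its weight is $(\gamma,t)+\frac z2(\gamma,\gamma)$. We need the following result, whose second part builds on work of Ginzburg and Vasserot.

\begin{theorem}[{\cite[Theorem 1.3, \S5, Theorem 7.11]{BKK}}]\label{t:BKK}
The coordinate ring of the open $\check N$-orbit in $\check G/\check B$ has a homogeneous basis $\{\theta_C\}$ indexed by the MV cycles, with $\theta_{\mathrm{pt}}=1$ and with the following properties. We extend $C\mapsto\theta_C$ linearly.
\begin{enumerate}
\item The divisor $x=0$ in the Beilinson--Drinfeld degeneration $C*C'$ is a sum of MV cycles, and it corresponds to $\theta_C\,\theta_{C'}$.
\item If $C$ has weight $\gamma$, then $\dv(\mathsf p_\gamma\mid C)$ is a sum of MV cycles, and it corresponds to $e\,\theta_C$.
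\end{enumerate}
\end{theorem}

In \cite{BKK} this ring appears as $\C[\check N]$, with $\check N$ acting by translation. We have used the action of $\check T$ to normalise the principal nilpotent to be our $e$.

\begin{proposition}\label{p:ring}
Let $\theta_k=\theta_{\Theta_k}$. The $\theta_{C_\n}$ form a basis of the subring $\C[\Oc]$, and $\C[\Oc]=\C[\theta_1,\dots,\theta_\ell]$. The difference $\theta_{C_\n}-\theta^\n$ is a combination of monomials $\theta^{\n'}$ with $H\cdot\n'<H\cdot\n$. Moreover, $\nabla_k[C_\n]$ corresponds to $\theta_k\theta_{C_\n}$, and
\[
\vol(C_\n)=\langle\theta_{C_\n}\rangle .
\]
\end{proposition}

\begin{proof}
By \eqref{e:excess}, only the term $\m=0$ occurs in $\nabla_k[C_\n]$. By Theorem~\ref{t:BKK}(1) it corresponds to $\theta_k\theta_{C_\n}$. By Proposition~\ref{p:leading} it equals $[C_{\n+\e_k}]$ plus cycles $C_{\n'}$ of smaller $H$-degree. This gives the triangularity, and it shows that the span of the $\theta_{C_\n}$ is the polynomial ring $\C[\theta_1,\dots,\theta_\ell]$.

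By Theorem~\ref{t:BKK}(2) this graded subring is stable under $e$, hence under each $e_i$, hence under $\check N$. Its spectrum has a dense $\check N$-orbit, and orbits of unipotent groups on affine varieties are closed. So the spectrum is the quotient of $\check N$ by a $\check T$-stable subgroup. Such a subgroup is determined by its roots, which must be the positive roots other than $\beta_1^\vee,\dots,\beta_\ell^\vee$. Therefore the quotient is $\Oc$.

Finally, by \eqref{e:vol} and Theorem~\ref{t:BKK}(2), the functional $\theta_{C_\n}\mapsto\vol(C_\n)$ satisfies the recursion of Lemma~\ref{l:Toda}. This recursion determines a functional from its value at $1$.
\end{proof}

For $z=0$, a formula of this kind for equivariant multiplicities of MV cycles is proved in \cite{BKK}.

\section{The proof that the quantum Chow module equals the Brieskorn lattice}\label{s:proof1}

We prove Theorem~\ref{t:1} for $Y$. The case of $X$, or of any other model, follows by setting some of the $q_k$ equal to zero. Let $\cD=S[q]\otimes\C[\Oc]$, with the operators $\nabla_k=z\partial_{q_k}+\theta_k$. We have two $S[q]$-linear maps
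\[
\pi_{\cF}:\cD\to\cF(Y),\quad\theta_{C_\n}\mapsto[C_\n],\qquad\qquad \pi_{\cB}:\cD\to\cB(Y),\quad g\mapsto g\omega .
\]
By Proposition~\ref{p:ring} both commute with the $\nabla_k$. The maps $\Pi\pi_{\cF}$ and $\Pi\pi_{\cB}$ agree at $q=0$, by the same proposition. Both turn $\nabla_k$ into $z\partial_{q_k}$, so they are equal. By Lemma~\ref{l:generate}, $\pi_{\cF}$ is surjective. We must show that $\pi_{\cB}$ is surjective with the same kernel.

The advantage of $Y$ is that $\theta_1,\dots,\theta_\ell$ are coordinates. Write $\partial_k=\partial/\partial\theta_k$, and consider the formal symbol $\Psi=\Delta^{-1}\exp(F|_{q=0}/z)$. The relations in $\cB(Y)$ merely express the action of the $q_k$, and we obtain
\begin{equation}\label{e:free}
\cB(Y)\cong S\otimes\C[\Xc]\cdot\Psi,\qquad g\omega\leftrightarrow g\Psi,\quad q_k\leftrightarrow-z\partial_k .
\end{equation}

\begin{lemma}\label{l:inj}
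The map $\Pi$ is injective on $\cB(Y)$. Hence $\ker\pi_{\cF}\subseteq\ker\pi_{\cB}$.
\end{lemma}

\begin{proof}
Let $g\in S\otimes\C[\Xc]$ have period zero, so that $\langle gh\rangle=0$ for all $h\in S\otimes\C[\Oc]$. Take $h=\Delta^{2M}\bar g$ with $M$ large, where the bar conjugates the coefficients of a Laurent polynomial in $a$. Suppose that $z<0$, and that $t$ is real with all $\beta_k(t)$ large. Then $\langle\ \rangle$ is a positive multiple of integration over $\mathbb R_{>0}^\ell$ against $\exp(F|_{q=0}/z)\,\omega$. So $g$ vanishes for all such $(t,z)$, and $g=0$.
\end{proof}

Let $\cV$ be the module of regular vector fields $\xi$ on $\Oc$ such that $\xi(\chi)$ is regular on $\Oc$. At the generic point of each component of $\{\Delta=0\}$, the function $y=1/\chi$ is a local equation, and $\xi(y)=-y^2\xi(\chi)$. This has two consequences. First, the determinant of any $\ell$ elements of $\cV$, written in the basis $\partial_k$, is divisible by $\Delta^2$. Second, each $\xi\in\cV$ is tangent to $\{\Delta=0\}$, so that
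\[
\rho(\xi):=\xi(F)+z\,\frac{d(\iota_\xi\omega)}{\omega}
\]
lies in $\cD$. Note that $\nabla_k\rho(\xi)=\rho(\theta_k\xi)$. The following statement is proved in Appendix~\ref{a:clean}.

\begin{proposition}\label{p:clean}
The map $\pi_{\cB}$ is surjective, and its kernel is spanned over $S[q]$ by $\rho(\cV)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:1}]
It remains to show that $\rho(\cV)\subseteq\ker\pi_{\cF}$. This kernel is stable under the $\nabla_k$, so it suffices to check this on a $\C[\Oc]$-basis of $\cV$. We construct such a basis from the geometry.

Let $f_k$ be the restriction of $\mathsf p_{\beta_k^\vee}$ to $\Theta_k$. By \eqref{e:excess} and Theorem~\ref{t:BKK}(2), the relation $R(\Theta_k,f_k)$ involves only MV cycles, and has degree at most one in $q$. So it gives an element
\[
r_k=\wt(f_k)\,\theta_k-e\theta_k-\sum_jq_jh_{jk}\ \in\ \ker\pi_{\cF},
\]
where $h_{jk}\in\C[\Oc]$ has weight $\beta_j^\vee+\beta_k^\vee$. Let $\xi_k=\sum_jh_{jk}\partial_j$, and define $\rho(\xi_k)\in S[q]\otimes\C[\Xc]$ by the formula above. The function $r_k+\rho(\xi_k)$ does not involve $q$, and by Lemma~\ref{l:inj} its class in $\cB(Y)$ is zero. By \eqref{e:free} it vanishes. Setting $t=z=0$, we get $\xi_k(\chi)=e\theta_k$. Thus $\xi_k\in\cV$ and $\rho(\xi_k)\in\ker\pi_{\cF}$.

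We claim that $\det(h_{jk})\ne0$. By Propositions~\ref{p:leading} and~\ref{p:ring}, $h_{jk}$ equals $c_{jk}\theta_j\theta_k$ plus monomials of smaller $H$-degree. Here $c_{jk}$ is the order of $f_k$ along $\Cont_{\e_j+\e_k}$ in the variety $\widehat\Theta_k$ of jets centred on $D_k$. The normal bundle of $D_k$ is pulled back from $Y_{k+1}$. Trivialise it over the open cell of $Y_{k+1}$, and let $\varphi$ be the function on $\widehat\Theta_k$ which records the normal derivative of a jet. The variety $\Cont_{\e_k}$ is the product of $\C^*$, with coordinate $\varphi$, and an affine space. Since $f_k$ is a nonconstant unit on it, $f_k$ is a constant times a nonzero power of $\varphi$. Now $\varphi$ vanishes along $\Cont_{2\e_k}$, and it is a unit along $\Cont_{\e_j+\e_k}$ for $j<k$. So the matrix $(c_{jk})$ is triangular with nonzero diagonal. The part of $\det(h_{jk})$ of top $H$-degree is $\det(c_{jk})\prod\theta_k^2$, which proves the claim.

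The determinant is divisible by $\Delta^2$, and both have weight $2\sum\beta_k^\vee$. So it is a nonzero constant times $\Delta^2$. By Cramer's rule, as in Saito's criterion for free divisors, $\xi_1,\dots,\xi_\ell$ is a basis of $\cV$.
\end{proof}

\section{The proof that the Brieskorn lattice equals the quantum $D$-module}\label{s:proof2}

Let $Z$ be a weak Fano model of $X$, so that $\cF(Z)=\cF(X)=\cB(X)$. Curve classes now refer to $Z$. Let $\nu=\dim H^*(Z)$ be the number of fixed points. The Novikov ring $\Lambda$ consists of the finite sums of homogeneous series $\sum c_\delta q^\delta$ over effective classes $\delta$, and $\Lambda'=\Lambda[q_i^{-1}]$. Let $\K$ be the fraction field of $\Lambda$. Let $\mathcal R$ be the ring of all series over effective classes with coefficients in $\C(t,z)$, and let $\LL\supset\K(t,z)$ be its fraction field.

\subsection{The quantum $D$-module and the $J$-function}

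Let $\cQ=H_T^*(Z)[z]\otimes\Lambda$, with the operators $zq_i\partial_{q_i}+D_i\star$. Define $\mathsf M=1+O(q)$, a matrix over $\mathcal R$, by
\[
(\mathsf M\alpha,\alpha')=(\alpha,\alpha')+\sum_{\delta\ne0}q^\delta\Bigl\langle\alpha,\frac{\alpha'}{z-\psi}\Bigr\rangle_{0,2,\delta}.
\]
We use the following facts \cite{Giv96,Iri17}.
\begin{enumerate}
\item[(i)] $\mathsf M$ turns $zq_i\partial_{q_i}+D_i\star$ into $zq_i\partial_{q_i}+D_i$. It preserves the pairing $(\alpha(-z),\alpha'(z))$, and $\mathsf M(1)$ is the $J$-function $1+\sum q^\delta\,\mathrm{ev}_*\frac1{z(z-\psi)}$.
\item[(ii)] For each cocharacter $\mu$ of $T$ there is a bijective shift operator on $\cQ\otimes_\Lambda\Lambda'$, which is semilinear for $t\mapsto t-z\mu$. After applying $\mathsf M$, it acts on the component at a fixed point by this substitution, followed by multiplication by a monomial in $q$ and by $\prod_\kappa[\kappa(t)]_{\langle\kappa,\mu\rangle}$. Here $\kappa$ runs over the tangent weights at that point \cite[Theorem~3.14]{Iri17}.
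\end{enumerate}
We normalise the monomial at $o$ to be $1$, and we set $\Pi_{\cQ}(\alpha)=(\mathsf M\alpha)|_o$. We have $D_i|_o=0$, and the tangent weights at $o$ are the $\beta_k$. So $\Pi_{\cQ}$ turns the connection into $zq_i\partial_{q_i}$ and the shift operator into \eqref{e:shift}.

\begin{proposition}\label{p:J}
We have $\Pi_{\cQ}(1)=\Pi[\mathrm{pt}]$.
\end{proposition}

\begin{proof}
Consider genus zero stable maps to $Z\times\PP^1$ of class $(\n,1)$ which have no bubble over $\infty$ and whose value at $\infty$ lies in $U$. They form an open substack $U\times\mathcal M$ of the graph space, where $\mathcal M$ is the locus on which this value is $o$. The virtual dimension of $\mathcal M$ is $-K\cdot\n$. Its $\C^*$-fixed points are the constant map with a tree attached over $0$. So by virtual localisation, the coefficient of $q^\n$ in $\Pi_{\cQ}(1)$ is the equivariant integral of $1$ over $[\mathcal M]^{\mathrm{vir}}$.

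We push forward along Givental's proper morphism $\mathcal M\to Q_{H\cdot\n}$ \cite{Giv96}. It is an isomorphism over $M_\n$, where $\mathcal M$ is unobstructed. Any other point of $\mathcal M$ consists of a curve $u\in M_{\n'}$ and trees of classes $\delta_1,\dots,\delta_p$, attached at distinct points $x_j$, with $p\geq1$. For fixed classes its image is determined by $(x,u)$.

The point $u(x_j)$ lies in the closure of the union of all trees of class $\delta_j$. This is a $U$-stable set, of some codimension $c_j$. If $-K\cdot\delta_j=0$, then $c_j\ge2$ by (a). If $-K\cdot\delta_j=1$, then $c_j\ge1$, because a rational curve which meets $U$ is free and so has anticanonical degree at least $2$. Thus $c_j-K\cdot\delta_j\ge2$ in all cases. By Lemma~\ref{l:smooth}, these pairs $(x,u)$ form a family of dimension at most
\[
-K\cdot\n'+\sum_j(1-c_j)\ <\ -K\cdot\n .
\]
So the virtual class pushes forward to $[\overline{M_\n}]$, which is zero unless $\n\in\N^{I(Z)}$. In that case $\mathrm{pt}*\Theta_\n\to\overline{M_\n}$ is finite of degree $\n!$, by Section~\ref{s:quasi} and Lemma~\ref{l:V}. Hence $\vol(\overline{M_\n})=\vol(\mathrm{pt}*\Theta_\n)/\n!$.
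\end{proof}

\subsection{Finite generation}

Let $\cF^+$ be the $\Lambda[t,z]$-submodule of $\cF(Z)\otimes_{\C[q]}\Lambda'$ generated by all the $\br C$. By Proposition~\ref{p:leading} it is stable under the $q_i\nabla_i$. Let $\mathfrak m\subset\Lambda$ be the ideal of series without constant term.

By the Bia\l ynicki-Birula decomposition, $A_*^{\bT}(\cJ)=H_T^*(Z)[z]$ is a free $S$-module of rank $\nu$. We apply Brion's theorem for connected solvable groups \cite[\S6.1]{Bri} to $U_r\rtimes\bT$. It says that the equivariant Chow group is generated by the subvarieties stable under this group and, being free, that its relations are generated by the $\wt(f)[V]-\dv f$ with $f$ an eigenfunction of this group. By Proposition~\ref{p:leading}, we get a well-defined map
\begin{equation}\label{e:special}
H_T^*(Z)[z]\to\cF^+/\mathfrak m\cF^+,\qquad[\widehat C]\mapsto\br C,
\end{equation}
which turns multiplication by $D_i$ into $q_i\nabla_i$. Choose cycles $V_1,\dots,V_\nu$ such that the $[\widehat V_j]$ form a basis.

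\begin{proposition}\label{p:finite}
The elements $\br{V_1},\dots,\br{V_\nu}$ generate $\cF^+$.
\end{proposition}

\begin{proof}
Fix $c\ge0$. The codimension of $\Cont_\n$ is at least $|\n|$ times the log canonical threshold of the boundary \cite{Mus}. So the cycles with $\codim\widehat C=c$ have bounded pole order, and hence bounded dimension and excess. By Lemma~\ref{l:generate} and homogeneity, their classes $\br C$ span a finite-dimensional complex vector space.

Let $\cF'$ be the submodule generated by the $\br{V_j}$, and assume that it contains all $\br E$ of degree less than $c$. Let $\br C$ have degree $c$. Express $[\widehat C]$ in the basis, and lift the relations used by means of Proposition~\ref{p:leading}. This shows that, modulo $\cF'$, the element $\br C$ is a finite $S$-linear combination of terms $q^\delta\br E$ with $\delta\ne0$ effective. Since $-K$ is nef, such a term lies in $\cF'$ unless $\br E$ has degree $c$, the coefficient is constant and $K\cdot\delta=0$.

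Let $\Lambda_0$ be the degree zero part of $\Lambda$, which is a local ring. We have shown that the $\br C$ of degree $c$ span a finitely generated $\Lambda_0$-submodule of $\cF^+/\cF'$ which equals its product with the maximal ideal. By Nakayama's lemma this submodule is zero.
\end{proof}

\subsection{Comparing the two lattices}

\begin{lemma}\label{l:poles}
Consider two free $\K[t,z]$-modules of finite rank, each with bijective operators which are semilinear for the substitutions $t\mapsto t-z\mu$. Let $g$ be a matrix over $\K(t,z)$ which intertwines these operators. If the entries of $g$ lie in $\mathcal R$, then their coefficients lie in $\C(z)[t]$.
\end{lemma}

\begin{proof}
The least common denominator of the entries of $g$ in $\K[t,z]$ is invariant, up to a scalar, under all the substitutions $t\mapsto t-z\mu$. So it does not depend on $t$. Hence $bg$ has entries in $\Lambda[t,z]$ for some nonzero $b\in\Lambda[z]$. Now solve for the coefficients of $g$ recursively, along a monomial order which refines the $H$-degree.
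\end{proof}

\begin{proposition}\label{p:irred}
The map $\Pi_{\cQ}:\cQ\otimes\K(t,z)\to\LL$ is injective.
\end{proposition}

\begin{proof}
Let $\cK$ be the kernel. By restriction to the fixed points, $\mathsf M(\cK\otimes\LL)$ is a subspace of $\LL^\nu$ which is stable under the operators $zq_i\partial_{q_i}+D_i$. We claim that it is a coordinate subspace. Take a nonzero vector in it of minimal support, with entry $1$ at a fixed point $y$. By minimality it is killed by all the $zq_i\partial_{q_i}+D_i-D_i|_y$. If it had a nonzero entry at $y'\ne y$, with leading monomial $q^\delta$, then we would have $z\delta_i=D_i|_y-D_i|_{y'}$ for all $i$. Both sides would vanish, contradicting (b). This proves the claim.

By (i), the orthogonal complement $\cK^\perp$ corresponds to the complementary coordinate subspace. So the projection $g$ onto $\cK$ along $\cK^\perp$ is defined over $\K(t,z)$, and it equals $\mathsf M^{-1}g_0\mathsf M$ for a coordinate projection $g_0$. By (ii) it commutes with the shift operators. By Lemma~\ref{l:poles} its constant term $g_0$ has no poles in $t$. So $g_0(1)$ is an idempotent of $H_T^*(Z)$. It vanishes at $o$, and $Z$ is connected. Therefore $g_0=0$.
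\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:2}]
By (b) there are $\nu$ monomials in the $D_i$ which form a basis of $H_T^*(Z)\otimes\C(t)$. Apply the corresponding monomials in the connection operators to $1\in\cQ$ and to $[\mathrm{pt}]\in\cF^+$. By Proposition~\ref{p:J} the two resulting families have the same periods. By Proposition~\ref{p:irred} these periods are linearly independent over $\K(t,z)$. Proposition~\ref{p:finite} now shows that $\cF^+$ is free on the $\br{V_j}$, and that $\Pi$ is injective on it.

Let $A$ and $B$ be the matrices of the two families in the bases $[\widehat V_j]$ and $\br{V_j}$. They have homogeneous entries in $\Lambda[t,z]$. By \eqref{e:special} they have the same constant term, and it is invertible over $\C(t)[z]$. Let $g=AB^{-1}$. Then $\Pi_{\cQ}\circ g=\Pi$. So $g$ sends $[\mathrm{pt}]$ to $1$ and intertwines the connections. It also intertwines the shift operators, which act bijectively on $\cF^+\otimes\K=\cB(X)\otimes\K$ by Theorem~\ref{t:1}.

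The entries of $g$ lie in $\mathcal R$, and their coefficients lie in $\C(t)[z]$. By Lemma~\ref{l:poles} these coefficients also lie in $\C(z)[t]$, so they are polynomials. The entries are homogeneous and $\deg q^\delta\ge0$, so they lie in $\Lambda[t,z]$. The same argument applies to $g^{-1}$. Hence $g$ is an isomorphism $\cF^+\cong\cQ$, and inverting the $q_i$ gives the first statement of the theorem.

At $z=0$ the isomorphism preserves the unit and turns multiplication by $q_i\theta_i$ into $D_i\star$. These operators generate both rings over $\K(t)$, and both rings are free over $\Lambda'[t]$. So it is a ring isomorphism. Setting $t=0$ gives the last statement.
\end{proof}

\section{Grassmannian Schubert varieties}\label{s:Grass}

Let $\lambda$ have $r$ rows and $k$ columns, and let $G=SL_n$ with $n=r+k$. The permutation $w$ is increasing on $[1,r]$ and on $[r+1,n]$, and $w(a)=a+\lambda_{r+1-a}$ for $a\le r$. The roots of $U$ are indexed by the boxes of $\lambda$. The box $(i,j)$ gives the matrix position $(r+1-i,r+j)$, a root of height $i+j-1$. The set $I(X)$ consists of the removable boxes. We write $i\times j$ for the rectangle with $i$ rows and $j$ columns.

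\subsection{The superpotential in Pl\"ucker coordinates}

By Grassmann duality we may regard $\check X_\lambda$ as a variety of $r$-planes, on which $p_\mu$ is the minor with row set $\{a+\mu_{r+1-a}\}_{a\le r}$. The open Schubert variety $\Xc_\lambda$ is a projected open Richardson variety \cite[\S5]{RW}. This means that taking the span of the first $r$ columns is an isomorphism $\check N_-\cap\check Bw\check B\to\Xc_\lambda$. The superpotential of \cite[\S4]{RW} is
\[
W^\lambda=\frac{p_{(1)}}{p_\emptyset}+\sum_{i=1}^{r-1}\frac{p_{(i\times\lambda_{i+1})\cup(i+1,1)}}{p_{i\times\lambda_{i+1}}}+\sum_{j=1}^{k-1}\frac{p_{(\lambda'_{j+1}\times j)\cup(1,j+1)}}{p_{\lambda'_{j+1}\times j}}+\sum_{c=(i,j)}q_c\frac{p_{(i-1)\times(j-1)}}{p_{i\times j}},
\]
where $\lambda'$ is the transpose, $\cup$ adds the indicated box, and $c$ runs over the removable boxes.

\begin{proposition}\label{p:RW}
Let $y^\iota$ be the conjugate of $y^{-1}$ by $\operatorname{diag}(1,-1,1,\dots)$. The map $y\mapsto y^\iota\check B$ is an isomorphism $\Xc_\lambda\to\Xc$ which pulls $W$ back to $W^\lambda$.
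\end{proposition}

\begin{proof}
The map is clearly an isomorphism, and $\chi(y^\iota\check B)=\sum_ay_{a+1,a}$. Let $E_c$ be the span of the first $c$ basis vectors.

We have $y_{r+1,r}=p_{(1)}/p_\emptyset$. Next let $a=r-i$ with $1\le i<r$, and let $m=\lambda_{i+1}$. The first $a$ columns of $y$ lie in $E_{a+m}$. So for an $a$-subset $J\subseteq[1,a+m]$, the Pl\"ucker coordinate with row set $J\cup[a+m+1,a+m+i]$ is the minor $\det y_{J,[1,a]}$ times a factor independent of $J$. Taking $J=[1,a-1]\cup\{a+1\}$ and $J=[1,a]$, we see that $y_{a+1,a}$ is the $i$-th term of the first sum in $W^\lambda$. The diagram automorphism of $SL_n$ transposes partitions, so the remaining entries $y_{a+1,a}$ give the second sum.

Write $y^{-1}\check B=uv\check B$, where $u=\bigl(\begin{smallmatrix}1&M\\0&1\end{smallmatrix}\bigr)$ and $M$ is supported on the positions given by $\lambda$. Let $M_{ij}$ be the entry for the box $(i,j)$. Column $b$ of $yu$ lies in $E_{w(b)}$. Let $(i,j)$ be removable, and put $a=r+1-i$ and $c=w(r+j)=r+j-i$. Column $r+j$ of $yu$ vanishes in the rows $c+1,\dots,c+i$, and in these rows column $r+j$ of $y$ is $(0,\dots,0,1)$. By Cramer's rule,
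\[
M_{ij}=(-1)^i\,\frac{\det y_{[c+1,c+i-1],[a+1,r]}}{\det y_{[c+1,c+i],[a,r]}}=(-1)^i\,\frac{p_{(i-1)\times(j-1)}}{p_{i\times j}} .
\]
The second equality holds because $y$ is lower unitriangular. Passing from $y^{-1}$ to $y^\iota$ multiplies $M_{ij}$ by $(-1)^{i+j-1}$. So the root coordinate $\vartheta_{ij}:=(-1)^{j-1}M_{ij}$ on $\Oc$ pulls back to the required ratio.

It remains to show that $\vartheta_{ij}$ is normalised like $\theta_{(i,j)}$. A matrix computation gives $e\vartheta_{11}=1$, and $e\vartheta_{ij}=\vartheta_{i-1,j}+\vartheta_{i,j-1}$ for all other boxes, where terms with an index $0$ are omitted. By Lemma~\ref{l:Toda}, at $t=0$ we have $\langle\vartheta_{ij}\rangle=\binom{i+j-2}{i-1}z^{1-i-j}$. On the other hand, consider the curves $1+A/s$, where $A$ has rank at most one and is supported on $i\times j$. They form a cycle of degree $\beta_{(i,j)}^\vee$ and of excess zero. For a removable box there is only one such cycle, namely $\Theta_{(i,j)}$. It is the cone over $\PP^{i-1}\times\PP^{j-1}$, so its volume at $t=0$ has the same value. Now apply Proposition~\ref{p:ring}.
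\end{proof}

\subsection{The weak Fano resolution}

Let $c_1,\dots,c_d$ and $R_1,\dots,R_d$ be as in the introduction. Let $n_j$ be the sum of the row and column index of $c_j$, let $D_j$ be the corresponding divisor, and let $b_j$ be the northwest box of $R_j$. A point of $Y$ is a configuration of subspaces of $\C^n$, one for each box of $\lambda$, in which the subspace of a box lies between those of its southern and eastern neighbours. Neighbours outside $\lambda$ carry the members of a fixed flag.

Zelevinsky's resolution $Z_\lambda$ remembers only the subspaces at $b_1,\dots,b_d$; see \cite{Zel} and \cite[\S5]{Per}. The subspace at $b_j$ varies freely between two subspaces, each of which is fixed or sits at an earlier $b_l$. So $Z_\lambda$ is a tower of Grassmann bundles with fibres $Gr_{h_j}(\C^{h_j+w_j})$, and the subspace at $b_d=(1,1)$ gives the birational map $Z_\lambda\to X_\lambda$.

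\begin{proof}[Proof of Theorem~\ref{t:3}]
The first statement is Proposition~\ref{p:RW}. The variety $Z_\lambda$ has Picard rank $d$, so it has exactly $d$ boundary divisors. Hence $Z_\lambda\to X_\lambda$ contracts no divisor. Condition (b) holds because $Z_\lambda$ lies in a product of Grassmannians.

Let $L_j$ be the pullback of the Pl\"ucker bundle from the $j$-th Grassmannian. We may choose a reduced word for $w$ which begins with the boxes weakly southeast of $b_j$. Applying \eqref{e:BS} to this initial subword gives $L_j\sim\sum_{l\in I_j}D_l$ on $Z_\lambda$, where $I_j$ indexes the removable boxes weakly southeast of $b_j$. Along the rim of $\lambda$, these boxes form the maximal run of consecutive removable boxes which contains $c_j$ and lies in $\{c_1,\dots,c_j\}$.

For each $m\ge1$, the set $\{c_l:n_l\ge m\}$ is an initial segment in our order. So each maximal run in it is some $I_j$. By \eqref{e:BS},
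\[
-K_{Z_\lambda}\sim\sum_ln_lD_l=\sum_{m\ge1}\ \sum_{n_l\ge m}D_l
\]
is therefore a sum of the nef classes $L_j$, and the term $m=1$ is $L_d$. So $-K_{Z_\lambda}$ is nef, and every curve on which it vanishes is contracted in $X_\lambda$. This proves (a).

Statement (1) now follows from Theorem~\ref{t:2}. Statement (2) follows because $\prod_j\binom{h_j+w_j}{h_j}=\dim H^*(Z_\lambda)$. Finally, $X_\lambda$ is Gorenstein exactly when all the $n_j$ are equal \cite[\S5]{RW}. In that case every order is allowed, and each $Z_\lambda$ is small in the sense of intersection cohomology \cite{Zel,Per}. This gives (3).
\end{proof}

\begin{example}
Let $\lambda=(4,4,2)$, the running example of \cite{RW}. Then $c_1=(2,4)$ and $c_2=(3,2)$, and the rectangles $R_1,R_2$ have sizes $2\times2$ and $3\times2$. So $Z_\lambda$ is a $Gr_3(\C^5)$-bundle over $Gr_2(\C^4)$. It is Fano, since $-K\sim6D_1+5D_2\sim L_1+5L_2$. Hence for \emph{all} nonzero $q_1,q_2$, the function $W^\lambda$ has $60$ critical points, counted with multiplicity. The opposite order gives the resolution which computes intersection cohomology, of dimension $45$. So the Gorenstein hypothesis in Theorem~\ref{t:3}(3) cannot be dropped.
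\end{example}

\appendix

\section{The Whittaker module on a Schubert cell}\label{a:clean}

Here we prove Proposition~\ref{p:clean}. We adapt the standard argument that the nondegenerate Whittaker $D$-module is clean, taking care not to invert $z$.

Identify $\cD$ with the $S$-algebra of operators generated by the $\theta_k$ and the $q_k=-z\partial_k$, with the $q_k$ written on the left. Then $\nabla_k$ is left multiplication by $\theta_k$, and by \eqref{e:free} the map $\pi_{\cB}$ applies an operator to $\Psi$. For $\xi\in\cV$, the element $\rho(\xi)$ is the unique operator of the form $-z\xi+(\text{function})$ which kills $\Psi$. Since $\nabla_k\rho(\xi)=\rho(\theta_k\xi)$, the $S[q]$-span of $\rho(\cV)$ is a left ideal. So it suffices to show that $S\otimes\C[\Xc]\Psi$ is generated by $\Psi$, with relations generated by operators $\rho(\xi)$.

The group $\Gamma=\check N_-\times\check T$ acts on $\mathcal E=\check G/\check N$, with orbits indexed by the Weyl group. The open orbit $\{\Delta\ne0\}$ is free. We embed $\Oc$ in $\mathcal E$ by $nv\check B\mapsto n\dot v\check N$; it is transversal to all orbits. The symbol $\Psi$ is the restriction of a symbol $\exp(\chi/z)\prod_i\Delta_i^{l_i/z}$ on the open orbit, with $l_i\in S$. For $\zeta\in\Lie\Gamma$, let $\hat\zeta$ be $z$ times its vector field. Then $\hat\zeta\Psi=\eta(\zeta)\Psi$ for a character $\eta:\Lie\Gamma\to S$, which is a nonzero constant on each simple root vector of $\check N_-$.

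Let $\cD_{\mathcal E}$ be the sheaf of operators generated over $S$ by functions and by $z$ times vector fields, and let
\[
\cW=\cD_{\mathcal E}\big/\textstyle\sum_\zeta\cD_{\mathcal E}(\hat\zeta-\eta(\zeta)).
\]
On the open orbit, $\cW=S\otimes\mathcal O\cdot\Psi$.

\begin{lemma}\label{l:clean}
The map $\cW\to\cW[\Delta^{-1}]$ is an isomorphism.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts on $\cW$ by conjugation of operators, and the derivative $\zeta_*$ of this action satisfies $z\zeta_*=\hat\zeta-\eta(\zeta)$. The kernel and cokernel inherit this structure, and they are supported on $\{\Delta=0\}$. Suppose that one of them is nonzero. Choose an orbit $\Gamma y$ which is open in its support, where $y$ represents a Weyl group element other than $1$, and remove the rest of the support. The sections killed by the ideal of $\Gamma y$ form a nonzero equivariant quasi-coherent sheaf on $\Gamma y$. Its fibre $\mathcal N$ at $y$ is a nonzero rational representation of the stabiliser.

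This stabiliser contains a simple root subgroup of $\check N_-$. Let $\zeta$ be its generator, so that $\zeta_*$ is locally nilpotent on $\mathcal N$. In local coordinates $b$ along the orbit and $c$ normal to it, write the vector field as $\sum f_i\partial_{b_i}+\sum g_{jk}c_k\partial_{c_j}$. Here $f_i(y)=0$, and the matrix $g(y)$ is nilpotent. On sections killed by all the $c_k$, the operator $c_k\cdot z\partial_{c_j}$ acts by $-z\delta_{jk}$. So $\hat\zeta$ acts on $\mathcal N$ by $-z\operatorname{tr}g(y)=0$. Hence the nonzero constant $\eta(\zeta)$ is locally nilpotent on $\mathcal N$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:clean}]
By Lemma~\ref{l:clean}, the restriction of $\cW$ to $\Oc$ is $S\otimes\C[\Xc]\Psi$. We compute this restriction in a second way.

By transversality the action map $\Gamma\times\Oc\to\mathcal E$ is smooth. So the pullback of $\cW$ is generated by $\Psi$, with relations given by the vertical vector fields and by the translation fields on $\Gamma$, which lift the fields $\zeta$. We use the relations of the second kind to eliminate all derivatives along $\Gamma$, and then restrict to $\{1\}\times\Oc$. The result is the quotient of $\cD$ by the left ideal generated by the operators $z\xi-\eta(\zeta)$. Here $\zeta\in\C[\Oc]\otimes\Lie\Gamma$ is any element whose vector field $\xi$ along $\Oc$ is tangent to $\Oc$.

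The fields in $\Lie\Gamma$ send $\chi$ to constants, so each such $\xi$ lies in $\cV$. The operator $z\xi-\eta(\zeta)$ kills $\Psi$, and therefore it equals $-\rho(\xi)$.
\end{proof}

\end{document}
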